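# Universality of Cardy's formula for planar triangulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider site percolation with parameter $\frac12$ on any sequence of plane triangulations whose angles are bounded away from $0$ and whose mesh tends to $0$. No periodicity, symmetry or stationarity is assumed. We prove that, along a subsequence, all crossing probabilities converge, and that the limit is Cardy's formula after a single quasiconformal change of coordinates. The distortion of this change of coordinates is at most that of the worst triangle. The theorem applies in particular to circle packings of arbitrary triangulations of bounded degree. For ergodic triangulations with bounded angles and edge-lengths, such as triangulated Penrose tilings, no subsequence is needed and the change of coordinates is linear.

## 1. Introduction and results

### 1.1. Overview

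The universality hypothesis predicts that critical planar percolation has a single large-scale behaviour, and that the underlying graph affects only the coordinates in which this behaviour is seen [16]. For crossing probabilities the prediction is Cardy's formula [7], proved by Smirnov [22] for site percolation on the triangular lattice.

Two routes to universality have been followed. The first uses the star–triangle transformation. Grimmett and Manolescu showed in this way that certain critical exponents, if they exist, are common to the inhomogeneous bond models on three lattices [11], and more generally to a class of isoradial graphs [12]. The comparison was extended to scaling limits in [8, 13], and conformal invariance for bond percolation on the square lattice has been announced in [19]. This route is confined to exactly solvable models.

The second route starts from Smirnov's colour-switching identity. The identity holds on every triangulation, but it yields holomorphy directly only when the faces are equilateral. Beffara analysed this obstruction [2], and treated periodic graphs assembled from large pieces of the triangular lattice [3]. A recent preprint of OpenAI [18] overcomes it for Poisson–Voronoi percolation, and Feng [9] outlines a related strategy for the high-temperature Ising model. In all these works the law of the graph is invariant under translations.

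The purpose of this paper is to show that no such homogeneity is needed. Benjamini [4] conjectured that percolation on a general triangulation is governed, in a coarse sense, by its discrete conformal geometry. For triangulations with bounded angles we prove an exact statement: every subsequential limit of the crossing probabilities is Cardy's formula for some complex structure. The theorem is analogous to the compactness theorem for elliptic equations with arbitrary oscillating coefficients [17].

Two ingredients are taken from [18]. One is an orthogonality identity for certain black cycles called *rims*, which we reprove in Section 2. The other is the idea that a local sum which is negligible around closed rims should be a gradient along open arcs. In [18] this idea is implemented using stationarity. Here we construct an effective Hermitian form for an arbitrary sequence of triangulations, and prove that it has rank one. The proof uses a blow-up argument, a moment bound for sums along loop-erased interfaces, and a direct gluing construction.

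The models and theorems are presented in the rest of this section. Rims are introduced in Section 2. The theorems are proved in Section 3, subject to two propositions that are established in Section 4.

### 1.2. The models

A *triangulation* $T$ is a locally finite family of Euclidean triangles in $\mathbb C$ that meet edge to edge. Its vertices are coloured black or white independently, with probability $\frac12$ each. We refer to [10] for the Harris and BK inequalities.

Let $\tau=e^{2\pi i/3}$. Label the sides of a triangle $t$ by $0,1,2$ in anticlockwise order, and direct each of them clockwise around $t$. The resulting vectors sum to zero, and so may be written as
$$e_j=p_t\tau^j+q_t\bar\tau^j,\qquad\text{where}\quad |p_t|^2-|q_t|^2=\tfrac4{\sqrt3}\operatorname{area}(t).\tag{1.1}$$
The *distortion* of $t$ is $|q_t/p_t|\in[0,1)$. It vanishes if and only if $t$ is equilateral.

Let $\Omega\subseteq\mathbb C$ be open. A sequence $(T_n)$ of triangulations is *admissible in* $\Omega$ if there exists $\theta>0$ such that, for every compact $K\subset\Omega$:

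(a) for large $n$, $T_n$ covers $K$, and the triangles meeting $K$ have all angles at least $\theta$;

(b) the largest diameter of these triangles tends to $0$.

The *distortion* $k$ of the sequence is the supremum over $K$ of the upper limit of the largest distortion of a triangle meeting $K$. By (a), $k<1$.

Here is a basic example. Take any simple triangulations of a disc with uniformly bounded degrees, and draw them by joining the centres of their circle packings. By the ring lemma [20], the sequence is admissible in every open set that is eventually covered and in which the radii tend to $0$. The radii need not be comparable to one another.

### 1.3. Crossing probabilities

A *quad* is a bounded Jordan domain $D$ with four boundary points $a,b,c,d$ in anticlockwise order. Let $g$ map $D$ conformally onto an equilateral triangle with vertices $g(a),g(b),g(c)$. In Carleson's form, Cardy's formula is
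$$\operatorname{Car}(D)=\frac{|g(d)-g(c)|}{|g(a)-g(c)|}.$$

An *approximation* of $D$ is a sequence of domains $D_n$, bounded by simple cycles of $T_n$ with marked vertices $a_n,b_n,c_n,d_n$, whose marked boundaries converge uniformly, as parametrized curves, to that of $D$. We say that $D_n$ is *crossed* if a black path in $\overline{D_n}$ joins the arcs $a_nb_n$ and $c_nd_n$.

We use two facts from [1, Chapter 5]. For measurable $\mu$ with $\|\mu\|_\infty<1$, there exists a quasiconformal homeomorphism $f$ of $\mathbb C$ with *Beltrami coefficient* $\mu$, meaning that $\bar\partial f=\mu\,\partial f$. Furthermore, every $W^{1,2}_{\rm loc}$ solution of this equation in a domain is a holomorphic function of $f$.

### 1.4. Principal results

**Theorem 1.1.** *Let $(T_n)$ be admissible in $\Omega$, with distortion $k$. There exist a subsequence and a quasiconformal homeomorphism $f$ of $\mathbb C$, whose Beltrami coefficient satisfies $\|\mu\|_\infty\le k$, such that along the subsequence*
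$$\mathbb P(D_n\text{ is crossed})\longrightarrow \operatorname{Car}(f(D))$$
*for every quad $D$ with $\overline D\subset\Omega$ and every approximation $(D_n)$ of $D$.*

The bound on $\mu$ is attained by linear images of the triangular lattice. By alternating between two such images, one sees that a subsequence is needed in general. Without passing to a subsequence, the theorem confines all limit points of the crossing probability to the values of Cardy's formula at moduli within a factor $(1+k)/(1-k)$ of that of $D$.

The coefficient $\mu$ is given by the local formula (3.6) below, and this identifies it for homogeneous triangulations.

**Theorem 1.2.** *Let $T$ be a random triangulation of $\mathbb C$, with angles bounded below and edge-lengths bounded above by positive constants, whose law is invariant and ergodic under translations. There exists a deterministic $\mu$ with $|\mu|<1$ such that, for almost every $T$, the conclusion of Theorem 1.1 holds for $\delta T$ in the full limit $\delta\to0$, with $f(z)=z+\mu\bar z$. If the law of $T$ is invariant under a rotation of order at least $3$, then $\mu=0$.*

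For instance, Cardy's formula holds in its usual form on almost every rhombic Penrose tiling with the short diagonals added. Periodic triangulations are included by means of a uniform random translation.

The argument relies on the symmetry between the two colours, and does not apply to lattices that are not self-matching. The Poisson–Delaunay triangulation of [18] has arbitrarily small angles and is not covered. We treat crossing probabilities only, and do not discuss convergence of interfaces.

## 2. Rims and orthogonality

Let $\Gamma$ be a finite graph embedded in the sphere, with all degrees at most $3$. Its faces are called *sites*, and are coloured fairly and independently. The edges that separate different colours form a uniform even subgraph of $\Gamma$. This subgraph is a union of disjoint circuits, called *interfaces*, which we orient with black on the left.

A *step* of an interface $L$ is a vertex of $L$ whose third edge, its *spoke*, points to the left. Declare two steps equivalent if their spokes lie in the same component of the topological space $\Gamma\setminus L$. The equivalence classes are the *rims* of $L$.

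The left side of $L$ is a disc, in which these components are disjoint connected sets. Two points of its boundary lie on a common face if and only if no component separates them. Therefore the rims form a non-crossing partition of the steps, and

> two edges of $L$ have the same site on their left if and only if the steps between them form a union of rims.

An *arc* is a portion of an interface between midpoints of edges, going at most once around. The successive sites on its left form a black walk. The *frontier* $\gamma(I)$ of an arc $I$ consists of those steps of $I$ whose rims are not contained in $I$. The displayed statement has the following consequences.

- **(R1)** The frontier $\gamma(I)$ is the simple path obtained by erasing loops from the black walk, and the rims contained in $I$ are the erased cycles. Both depend only on the walk.
- **(R2)** The steps of $\gamma(I)$ lying in a sub-arc $I'$ form the frontier of a sub-arc of $I'$. A rim with more than one step is the union of two frontiers.
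- **(R3)** If the walk leaves a site at one step and first returns to it at another, then these two steps and the frontier of the arc between them form a rim.

Label the edges at each vertex $t$ of degree $3$ by $0,1,2$ in anticlockwise order. For a rim $P$, let $Z_t(P)=\tau^j$ if $t$ is a step of $P$ with spoke $j$, and $Z_t(P)=0$ otherwise. The next identity is from [18]. Its proof is a form of colour switching, as in [15, 22].

**Proposition 2.1.** *For $t\ne u$, we have $\mathbb E\sum_P Z_t(P)\overline{Z_u(P)}=0$. Moreover $\mathbb E\sum_P|Z_t(P)|^2\le\frac38$, with equality if the three sites at $t$ are distinct.*

*Proof.* The second statement is immediate. Fix edges $j$ at $t$ and $j'$ at $u$. The probability that $t$ and $u$ are steps of one rim, with these spokes, is a fixed multiple of the number of pairs $(L,\eta)$ of the following kind. The circuit $L$ passes through $t$ and $u$ and avoids both spokes, the spokes lie in one component of $\Gamma\setminus L$, and $\eta\supseteq L$ is an even subgraph.

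For each such $L$, fix a path from $t$ to $u$ through that component. Addition of this path modulo $2$ is a bijection from the even subgraphs containing $L$ to the subgraphs containing $L$ whose odd vertices are exactly $t$ and $u$. We are therefore counting the subgraphs that consist of disjoint circuits and three internally disjoint paths from $t$ to $u$, one of which begins with $j$ and ends with $j'$.

By planarity, three such paths match the labels at $t$ with those at $u$ in reverse cyclic order. The count is thus a function $N(j+j')$ of $j+j'$ modulo $3$, and $\sum_{j,j'}\tau^{j-j'}N(j+j')=0$. ∎

A *weight* $b$ assigns complex numbers $b(t,j)$ to the possible steps, with $\sum_jb(t,j)=0$ for each $t$. We write $b(P)$ and $b(\gamma)$ for sums over the steps of a rim or frontier, and $|b|_2^2=\sum|b(t,j)|^2$. Since $b(t,j)=\beta_t\tau^j+\beta_t'\bar\tau^j$ for some $\beta_t,\beta_t'$, Proposition 2.1 gives
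$$\mathbb E\sum_P|b(P)|^2\le|b|_2^2.\tag{2.1}$$

We apply these notions to the dual graph of a triangulation $T$, drawing interfaces by straight segments between midpoints of edges. A step is then a directed black edge of $T$, belonging to the triangle on its right. A weight is a function on directed edges that sums to zero clockwise around each triangle. An example is the increment $d\varphi$ of a function $\varphi$ on the plane. The restriction of a weight to any set of triangles is a weight. We call $b$ *tame* if $|b(e)|\le|e|$ for all $e$.

Let $Q$ be an open convex set. An arc is *inside* $Q$ if every edge that it meets has both endpoints in $Q$. A *crosscut* of $Q$ is a maximal arc inside $Q$ that is not an entire closed interface.

For a square $Q$, let $\Gamma_Q$ be the graph formed by the duals of the edges having an endpoint in $Q$. Its sites are the vertices in $Q$ and one exterior site. Indeed, a vertex outside $Q$ lies in a closed half-plane disjoint from $Q$, and has a neighbour strictly further into that half-plane.

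**Lemma 2.2.** *For a square $Q$ and a weight $b$,*
$$\mathbb E\Big(\sum_I|b(\gamma(I))|^2+\sum_P|b(P)|^2\Big)\le2|b|_2^2,$$
*where $I$ ranges over the crosscuts of $Q$, and $P$ over the rims contained in arcs inside $Q$.*

*Proof.* Restrict $b$ to the triangles contained in $Q$, and apply (2.1) to $\Gamma_Q$ on the event that the exterior site is black. Each crosscut is then preceded by a step from the exterior site and followed by a step to it. By (R3), its frontier together with these two steps is a rim. ∎

## 3. Universality of crossing probabilities

Constants $c,C$ depend only on $\theta$ unless otherwise indicated. Statements about a single triangulation $T$ concern discs $B(x,r)$ and squares of which a large fixed dilate is covered by triangles with angles at least $\theta$, none of them touching the boundary of $T$. Arcs are called *disjoint* if no two pass through the same triangle.

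### 3.1. The box-crossing property

Let $h(x)$ be the largest diameter of a triangle containing $x$. By the angle bound, degrees are bounded, triangles that meet have comparable diameters, and the triangles meeting $t$ cover a neighbourhood of $t$ of width $c\operatorname{diam}t$. Hence there exists $C_0$ such that:

- **(G1)** $h(y)\le C_0(h(x)+|x-y|)$. The disc $B(x,h(x)/C_0)$ contains at most one vertex and meets at most $C_0$ triangles.
- **(G2)** If $r\ge h(x)$, the triangles meeting $B(x,r)$ lie in $B(x,C_0r)$. The outer boundary of their union is a simple cycle, denoted $\mathcal C(x,r)$.
- **(G3)** Every arc satisfies $\operatorname{diam}\gamma(I)\le C_0\operatorname{diam}I$.

**Lemma 3.1.** *There exist $\Lambda,c>0$ such that, for $r\ge h(x)$, the annulus $B(x,\Lambda r)\setminus B(x,r)$ contains a black circuit around $x$ with probability at least $c$.*

*Proof.* We begin with an estimate in a slit annulus. Let $\rho\ge h(y)$, let $R/\rho$ be large, and let $\pi$ be a fixed path of $T$ from $B(y,\rho)$ to the complement of $B(y,R)$. We claim that the probability of a monochromatic path between these two sets, disjoint from $\pi$ outside $B(y,\rho)$, is at most $C/\log(R/\rho)$.

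Cut the region between $\mathcal C(y,\rho)$ and $\mathcal C(y,R/C_0)$ along a subpath of $\pi$, to obtain a triangulated disc. Merge the vertices of both cycles into one site, joining them through the exterior of the disc. Merge the remaining vertices on the two sides of the slit into two further sites. With probability $\frac18$, the first site is black and the other two are white.

Suppose that this occurs, and that there is a black crossing that avoids the slit. The interface along one side of the slit then runs from one cycle to the other. By (R3), some rim is a path between the two cycles.

Let $\varphi$ equal $0$ on $B(y,C_0\rho)$ and $1$ outside $B(y,R/C_0)$, and be affine in $\log|z-y|$ in between. That rim has $|d\varphi(P)|=1$, whereas $|d\varphi|_2^2\le C/\log(R/\rho)$ by (G1) and the angle bound. The claim follows from (2.1) and colour symmetry.

Now cover $B(x,C_0r)$ by at most $C\epsilon^{-2}$ discs $B(y,\epsilon r)$, where $\epsilon$ is a small constant. For each disc, consider the event that a white path starts there at a vertex of $\mathcal C(x,r)$, thereafter stays strictly outside this cycle, and leaves $B(x,2C_0r)$. This event has probability at most $\frac12$. Indeed, if $h(y)>\sqrt\epsilon\,r$, the disc contains at most one vertex. Otherwise we apply the claim with $\rho=\sqrt\epsilon\,r$, $R=r/2$ and $\pi\subset\mathcal C(x,r)$.

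By the Harris inequality, none of these events occurs with probability at least $c$. Planar duality then provides the black circuit. ∎

By considering disjoint annuli, we obtain $\kappa\in(0,1)$ such that, for $R>r\ge h(x)$,
$$\mathbb P\big(\text{an arc or a monochromatic path meets both }B(x,r)\text{ and }\partial B(x,R)\big)\le C(r/R)^\kappa.\tag{3.1}$$

**Lemma 3.2.** *Let $a>0$. The largest number of disjoint arcs of diameter at least $ar$ that meet $B(x,r)$ has an exponential tail, with constants depending only on $a$ and $\theta$. The same holds for the number of rims with these properties.*

*Proof.* Cover $B(x,r)$ by discs $B(y,\epsilon r)$, with $\epsilon$ small in terms of $a$. If $h(y)>\sqrt\epsilon\,r$, the disc meets boundedly many triangles, and hence boundedly many of the arcs or rims. Otherwise, each arc or rim that meets it supplies a black path across a fixed annulus about $y$ to which Lemma 3.1 applies. Each vertex lies on boundedly many of these paths. By Menger's theorem, their number is at most $C$ times the largest number of vertex-disjoint black crossings, and the BK inequality applies. ∎

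### 3.2. The effective form

Let $(T_n)$ be admissible in $\Omega$. For a complex $1$-form $\alpha=\alpha_1dz+\alpha_2d\bar z$, define weights on the sides of $t$ by
$$V^\alpha(e_j)=\alpha_1e_j+\alpha_2\bar e_j,\qquad U^\alpha(e_j)=(\alpha_1p_t+\alpha_2\bar q_t)\tau^j,$$
where $\alpha$ is evaluated at the centroid $z_t$ of $t$. By (1.1),
$$V^\alpha=U^\alpha+\overline{U^{\bar\alpha}}.\tag{3.2}$$

Call a rim *$s$-small* if its entire interface is a circuit of $T_n$ with diameter at most $s$. Let $z_P$ be the barycentre of the vertices of $P$. For constant forms $\ell\in\mathbb C^2$, put
$$E_n(\ell)=\tfrac38\sum_t|\ell_1p_t+\ell_2\bar q_t|^2\delta_{z_t},\qquad R_{n,s}(\ell)=\mathbb E\sum_{P\ s\text{-small}}|U^\ell(P)|^2\delta_{z_P}.$$
These are measures with values in the non-negative Hermitian forms on $\mathbb C^2$. The second is considered only at distance more than $3s$ from $\partial\Omega$. By Proposition 2.1, the mass given by $R_{n,s}$ to a compact set is at most that given by $E_n$ to its $3s$-neighbourhood, for large $n$.

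Pass to a subsequence along which $E_n\to E$ and $R_{n,s}\to R_s$ vaguely for all dyadic $s$. This is the subsequence of Theorem 1.1. By the angle bound, $E$ has a bounded density. As $s\downarrow0$, $R_s$ decreases to some $R_0\le E$. The *effective form* $A=(A_x)_{x\in\Omega}$ is the density of $E-R_0$. It is bounded and non-negative, and we abbreviate $\int A_x(\alpha(x))\,dx$ to $\int A(\alpha)$.

A rim is a closed path, so $V^{dz}(P)=0$, and $|U^{dz}(P)|=|U^{d\bar z}(P)|$ by (3.2). Together with (1.1), this implies that almost everywhere
$$A(dz)-A(d\bar z)=\frac{\sqrt3}2,\qquad A(d\bar z)\le\frac{\sqrt3}2\,\frac{k^2}{1-k^2}.\tag{3.3}$$

The effective form measures the contribution of large interfaces. Let $\alpha$ be continuous with compact support in $\Omega$. Let $\Gamma_n$ be any graphs as in Section 2 that agree with the dual of $T_n$ on a fixed neighbourhood of this support. For a weight $b$ on $\Gamma_n$, write
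$$\|b\|_s^2=\mathbb E\sum_{P\text{ not }s\text{-small}}|b(P)|^2\le|b|_2^2 .$$

**Lemma 3.3.** *We have*
$$\lim_{s\to0}\limsup_{n\to\infty}\Big|\,\|U^\alpha\|_s^2-\int A(\alpha)\Big|=0.\tag{3.4}$$

*Proof.* By Proposition 2.1, the expected sum of $|U^\alpha(P)|^2$ over all rims equals $\int E_n(\alpha)$.

Partition the plane into squares $S$ of side $s$ and centre $z_S$. If $P$ is $s$-small with $z_P\in S$, then $U^\alpha(P)-U^{\alpha(z_S)}(P)$ is the sum along $P$ of the weight $U^{\alpha-\alpha(z_S)}$ restricted to $B(z_S,5s)$. Apply (2.1) to each $S$ and sum. The expected sum of squares of these differences is at most a constant times the square of the modulus of continuity of $\alpha$ at scale $5s$.

The contribution of the $s$-small rims therefore differs from $\int R_{n,s}(\alpha)$ by an amount that vanishes as $n\to\infty$ and then $s\to0$. ∎

### 3.3. Proofs of Theorems 1.1 and 1.2

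The central step is the following proposition, which is proved in Section 3.4.

**Proposition 3.4.** *For almost every $x$, the form $A_x$ is degenerate.*

By (3.3), $A_x$ then has rank one, and
$$A_x(\ell)=A_x(dz)\,\big|\ell_1-\overline{\mu(x)}\,\ell_2\big|^2,\qquad|\mu(x)|\le k.\tag{3.5}$$
In terms of the associated sesquilinear form,
$$\mu=-A(dz,d\bar z)/A(dz,dz).\tag{3.6}$$
Set $\mu=0$ outside $\Omega$, and let $f$ have Beltrami coefficient $\mu$.

*Proof of Theorem 1.1.* Denote the boundary arcs $ab$, $bc$, $ca$, and their discrete versions, by $\partial_0,\partial_1,\partial_2$. Complete $D_n$ to a triangulation of the sphere by adding a triangle $u$ with vertices $v_0,v_1,v_2$, and joining $v_j$ to every vertex of $\partial_j$. Let $\Gamma_n$ be the dual graph.

With probability $\frac18$, $v_j$ is white and the other two added vertices are black. In that case $u$ is a step of a rim $P_j$. This rim consists of the edge $v_{j-1}v_{j+1}$ and the simple black path between its endpoints that is closest to $v_j$. Since $v_0,v_1,v_2$ occur in clockwise order around $u$, we may choose the labels so that $\overline{Z_u(P_j)}=\tau^j$.

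Let $H_{n,j}(z)$ be the conditional probability that $z$ lies on $P_j$ or to its left, that is, on the side away from $\partial_j$. Then $F_n=\sum_j\tau^jH_{n,j}$ is Smirnov's observable.

We first recall its boundary behaviour, following [22] and [6, Chapter 7]. Suppose that $z$ and $z'$ are joined in $\overline{D_n}$ by a path of diameter $\eta$. If $P_j$ meets this path, then its interface passes nearby, and this interface joins the two ends of $\partial_j$. By (3.1),
$$|H_{n,j}(z)-H_{n,j}(z')|\le C_D\,\eta^\kappa+o(1).$$
The Riemann maps onto $D_n$ converge uniformly on the closed disc, by Radó's theorem. In these coordinates, every subsequence has a further subsequence along which each $H_{n,j}$ converges uniformly, to a continuous function $H_j$ on $\overline D$.

Let $z$ be a vertex of $\partial_2$. By (3.1), $H_{n,2}(z)\to0$. Furthermore, $H_{n,1}(z)$ is the probability of a black path from $ab$ to $cz$, and $H_{n,0}(z)$ is that of a black path from $bc$ to $za$. These two probabilities sum to $1$, by duality and colour symmetry. The other arcs are treated similarly.

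Thus $F=\sum_j\tau^jH_j$ maps $a,b,c$ to $\tau,\tau^2,1$, and maps each boundary arc into the corresponding side of the triangle with these vertices. In addition,
$$\mathbb P(D_n\text{ is crossed})\to H_1(d)=\frac{|F(d)-F(c)|}{|F(a)-F(c)|}.\tag{3.7}$$

Next let $\alpha$ be a smooth form with compact support in $D$. For a side $e$ of $t$, we have $|V^\alpha(e)-\int_e\alpha|\le C_\alpha(\operatorname{diam}t)^2$. The probability that $t$ is a step of $P_j$ tends uniformly to $0$, by (3.1). By Stokes's theorem,
$$\mathbb E\sum_PV^\alpha(P)\overline{Z_u(P)}=\tfrac18\int_DF_n\,d\alpha+o(1).$$

Insert (3.2) on the left side. The term $U^\alpha$ contributes nothing, by Proposition 2.1. At most one rim has $Z_u\ne0$, and it is not $s$-small, so the other term contributes at most $\|U^{\bar\alpha}\|_s$ in modulus. By (3.4),
$$\Big|\int_DF\,d\alpha\Big|\le8\Big(\int A(\bar\alpha)\Big)^{1/2}.$$

Since $A$ is bounded, $F$ has a square-integrable gradient. The left side equals $|\int dF\wedge\alpha|$, and the inequality extends by density to all square-integrable $\alpha$. Take $\alpha=\psi\,(dz+\mu\,d\bar z)$, with $\psi$ an arbitrary test function. By (3.5), $A(\bar\alpha)=0$. Hence $dF\wedge(dz+\mu\,d\bar z)=0$, which is to say that $\bar\partial F=\mu\,\partial F$.

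It follows that $F=g\circ f$, where $g$ is holomorphic in $f(D)$ and continuous on its closure. On the boundary, $g$ winds once around the boundary of the triangle. By the argument principle, $g$ is a conformal bijection onto the triangle. The limit in (3.7) is therefore $\operatorname{Car}(f(D))$, whichever further subsequence was chosen. ∎

*Proof of Theorem 1.2.* Form the measures of Section 3.2 for $T$ itself. Let $\bar E$ and $\bar R_m$ be their intensities, where $m\le\infty$ bounds the diameter of the closed interfaces. By Proposition 2.1 and monotone convergence, $\bar R_m\uparrow\bar R_\infty\le\bar E$.

Fix $s$ and a finite $m$. For small $\delta$, the measure of $s$-small rims of $\delta T$ lies between the rescaled measures with cut-offs $m$ and $\infty$. By the ergodic theorem, almost surely the limits of Section 3.2 exist as $\delta\to0$, with $E=\bar E\,dx$ and $R_s=\bar R_\infty dx$ for all $s$. Thus $A=\bar E-\bar R_\infty$ is deterministic and constant, and so is $\mu$.

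A rotation through $\vartheta$ multiplies $A(dz,d\bar z)$ by $e^{2i\vartheta}$, and this gives the last assertion. ∎

### 3.4. Proof of Proposition 3.4

We need two results on sums along frontiers, both proved in Section 4. For a weight $b$ and an arc or closed interface $I$, let
$$m_b(I)=\max\{|b(\gamma(I'))|:I'\text{ a sub-arc of }I\}.$$
Suppose that $b$ is supported on triangles contained in $B(x,r)$, and let $Q$ be the open square with centre $x$ and side $4r$. Put
$$Y(b;x,r)=\sum_{I\text{ a crosscut of }Q}m_b(I)+\max_{L\text{ closed, inside }Q}m_b(L).$$
This variable depends only on the colours in $Q$. By (R2), whatever the graph and the colours outside $Q$, every frontier satisfies $|b(\gamma)|\le2Y$, and every rim satisfies $|b(P)|\le4Y$.

**Proposition 3.5.** *For every $p<\infty$, there exists $K=K(p,\theta)$ such that, for all tame $b$ as above and all $\lambda>0$,*
$$\mathbb P\big(Y(b;x,r)>\lambda r\big)\le(K/\lambda)^p.$$

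To avoid repeated extraction of subsequences, we fix a free ultrafilter $\mathcal U$ on $\mathbb N$. Write $b1_S$ for the restriction of $b$ to the triangles with centroid in $S$.

**Proposition 3.6.** *Let $(T_n)$ be admissible in $\mathbb C$, and let $b_n$ be tame weights. Suppose that, for all $s,R>0$,*
$$\max\{|b_n(P)|:P\text{ a rim of a closed interface in }B(0,R)\text{ with diameter}>s\}\to0\tag{3.8}$$
*in probability. There exists a Lipschitz function $\varphi:\mathbb C\to\mathbb C$ such that, for every dyadic square $S$ and every square $Q$,*
$$\max_{I\text{ inside }Q}\big|\big((b_n-d\varphi)1_S\big)(\gamma(I))\big|\to0\quad\text{in probability along }\mathcal U.$$

*Proof of Proposition 3.4.*

**Step 1. Blow-up.** Almost every $x_0$ is a Lebesgue point of the densities of $E$ and $R_0$, and satisfies
$$\lim_{s\to0}\limsup_{r\to0}r^{-2}(R_s-R_0)(B(x_0,r))=0.$$
The last property holds because the absolutely continuous parts of $R_s-R_0$ have densities that decrease to $0$.

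Fix such a point, and magnify about it by the factor $2^i$. For fixed $s,s'$ and large $i$, we have $R_0\le R_{2^{-i}s}\le R_{s'}$. The magnified and renormalized versions of $E$ and $R_{2^{-i}s}$ therefore converge vaguely, to measures whose constant densities are those of $E$ and $R_0$ at $x_0$.

Magnify $T_{n_i}$ by $2^i$, where $n_i\to\infty$ sufficiently fast. We obtain a sequence admissible in $\mathbb C$, again denoted $(T_n)$, whose effective form is the constant $A_{x_0}$ and for which $R_s$ does not depend on $s$. We take $\Gamma_n=\Gamma_{Q_n}$, with squares $Q_n$ increasing slowly to $\mathbb C$.

Since $R_{n,s'}-R_{n,s}\to0$ for all dyadic $s<s'$, the weights $U^\ell$ satisfy (3.8). They are tame up to a constant factor. Proposition 3.6 provides Lipschitz functions $\varphi_\ell$, which we may take to be linear in $\ell$.

**Step 2. Convergence in norm.** Let $\alpha$ be a finite sum of constant forms multiplied by indicators of dyadic squares. Let $\widetilde V^\alpha$ be the weight equal to $d\varphi_{\alpha(z_t)}$ on each triangle $t$, and put $b=U^\alpha-\widetilde V^\alpha$. We claim that
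$$\lim_{\mathcal U}\|b\|_s=0,\qquad s>0.\tag{3.9}$$

By (3.1), all interfaces meeting the support of $b$ lie in a large fixed square with probability close to $1$. By Proposition 3.6 and (R2), $\max_P|b(P)|\to0$ in probability. This maximum has bounded moments of all orders, by Proposition 3.5. So does the number of rims of diameter exceeding a fixed $\rho_0$ that meet the support, by Lemma 3.2. The contribution of these rims to $\|b\|_s^2$ therefore tends to $0$.

Now let $\rho\le\rho_0$ be dyadic and $y\in\rho\mathbb Z^2$. Consider the rims with diameter in $(\rho/2,\rho]$ that meet $B(y,\rho)$. Such rims can exist only if $h(y)\le C\rho$. Their number, and the largest value of $|b(P)|/\rho$ among them, have bounded moments. If one of them is not $s$-small, then an event of probability at most $C(\rho/s)^\kappa$ occurs, by (3.1). By the Cauchy–Schwarz inequality, their contribution is at most $C_\alpha\rho^2(\rho/s)^{\kappa/2}$. The sum over $y$ and $\rho$ is at most $C_\alpha(\rho_0/s)^{\kappa/2}$, and (3.9) follows.

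**Step 3. A null vector.** For almost every $x$, define the linear map $M_x:\mathbb C^2\to\mathbb C^2$ by $M_x\ell=d\varphi_\ell(x)$. Let $x_1$ be a Lebesgue point of $x\mapsto M_x$, and write $M=M_{x_1}$.

For a Lipschitz function $\psi$ and a square $S$,
$$\limsup_n|d\psi\,1_S|_2^2\le C\int_S|\nabla\psi|^2,$$
by almost-everywhere differentiability, the angle bound and Fatou's lemma. Apply this to $\varphi_\ell$ minus the linear function with differential $M\ell$. Using (3.9) and (2.1), we find that
$$\lim_{\mathcal U}\|U^\alpha-V^{M\alpha}\|_s^2\le C\int|(M_x-M)\alpha(x)|^2\,dx.$$
By (2.1) again, this inequality extends to continuous $\alpha$ with compact support.

Suppose that $\alpha$ is smooth with compact support, and that $M\alpha$ is the differential of a smooth compactly supported function $\chi$. Then $|V^{M\alpha}-d\chi|_2\to0$, while $d\chi(P)=0$ for every rim. By (3.4),
$$\int A_{x_0}(\alpha(x))\,dx\le C\int|(M_x-M)\alpha(x)|^2\,dx.\tag{3.10}$$

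There exists a non-zero form $\alpha_0$ of this kind. If $M$ is invertible, take $M^{-1}d\chi$ for any non-zero $\chi$. If not, take a form with values in the kernel of $M$.

The forms $\alpha_0((x-x_1)/r)$ are of the same kind. Substitute them in (3.10), divide by $r^2$, and let $r\to0$. We obtain $\int A_{x_0}(\alpha_0(x))\,dx=0$, so that $A_{x_0}$ is degenerate. ∎

## 4. Sums along interfaces

It remains to prove Propositions 3.5 and 3.6. Both rest on the same decomposition. A frontier is assembled from large crosscuts and large rims, up to errors located on sets of dimension less than one.

### 4.1. Four arms

Let $0<s<\eta\le1$. Call $y\in s\mathbb Z^2$ an *$(s,\eta)$-double point* if $h(y)\le s$ and four disjoint arcs of diameter at least $\eta$ meet $B(y,s)$. The next lemma adapts arguments of Garban [21, Appendix B] and van den Berg and Nolin [5]. In the summed form given here, these arguments do not need translation invariance.

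**Lemma 4.1.** *The mean number of $(s,\eta)$-double points in a square of side $5$ is at most $C_\eta s^{-1+\kappa/2}$.*

*Proof.* Let $\eta_1$ be a small constant multiple of $\eta$. We may assume that $s/\eta_1$ is small. It suffices to count the double points in a disc $B(z,\eta_1)$ with $h(z)\le s$.

Let $\Delta$ be the triangulated disc bounded by $\mathcal C(z,2C_0\Lambda\eta_1)$, so that $\Delta\subset B(z,\eta/4)$. Delete the vertices in $B(z,2\eta_1)$, and call a black cluster of the rest of $\Delta$ *long* if it meets both $\partial\Delta$ and $B(z,2C_0\eta_1)$. Let $N$ be the number of black clusters of $\Delta$ that contain a long cluster. By Lemma 3.1 and the BK inequality, $\mathbb EN^2\le C$. Turning vertices of $B(z,2\eta_1)$ black cannot increase $N$.

For $y\in s\mathbb Z^2\cap B(z,\eta_1)$ with $h(y)\le s$, let $\mathcal V_y$ be the set of vertices in $B(y,C_0\Lambda s)$. After splitting these points into boundedly many classes, we may assume that the sets $\mathcal V_y$ are disjoint. Let $G_y^+$ and $G_y^-$ be the events that $\mathcal V_y$ contains a black, respectively white, circuit around $B(y,C_0s)$. The variables
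$$X_y=1_{G_y^-}/\mathbb P(G_y^-)-1_{G_y^+}/\mathbb P(G_y^+)$$
are bounded and centred.

By the Harris inequality and Strassen's theorem, the colouring $\sigma$ may be coupled with a blacker colouring $\sigma^+$ conditioned on $G_y^+$, and with a whiter colouring $\sigma^-$ conditioned on $G_y^-$, both equal to $\sigma$ outside $\mathcal V_y$. Always $N(\sigma^-)\ge N(\sigma^+)$.

If $y$ is double in $\sigma$, there are four arms of alternating colours from $B(y,C_0s)$ to $\partial\Delta$. The long clusters containing the outer ends of the two black arms are joined in $\sigma^+$ and separated in $\sigma^-$. Therefore
$$\mathbb P(y\text{ is double})\le\mathbb E\big(N(\sigma^-)-N(\sigma^+)\big)=\mathbb E(NX_y).$$

Reveal all colours outside $\bigcup_y\mathcal V_y$. Then repeatedly reveal a set $\mathcal V_y$ adjacent to a vertex that is known to be joined to $\partial\Delta$ by a black path in $\Delta$. When no such set remains, $N$ is determined. Let $\xi_y$ be the indicator that $\mathcal V_y$ is revealed.

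We have $\mathbb E(NX_y)=\mathbb E(NX_y\xi_y)$, and $\sum_yX_y\xi_y$ is the final value of a martingale. By (3.1), its second moment is at most $C\sum_y\mathbb E\xi_y\le C_\eta s^{-2+\kappa}$. The Cauchy–Schwarz inequality completes the proof. ∎

### 4.2. Decomposition of an arc

If an arc $I$ is cut into consecutive pieces $I'$ and $I''$, we call
$$b(\gamma(I'))+b(\gamma(I''))-b(\gamma(I))$$
a *defect* of $I$. It equals the sum of $b(P)$ over the rims contained in $I$ that have steps in both pieces.

Fix $\varepsilon=\kappa/10$ and a square $Q$ of side $4$. Given a weight $b$ and scales $g$ and $s$, we use the following quantities.

- $H(\rho)$ is the largest value of $|b(\gamma)|$ over the frontiers, with diameter at most $\rho$, of arcs inside $Q$.
- $H^*=\sup\{\rho^{\varepsilon-1}H(\rho):s\le\rho\le\frac14\}$.
- $W_{\rm rim}$ is the largest value of $|b(P)|$ over the rims of diameter at least $s$ contained in arcs inside $Q$.
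- $W_{\rm cut}$ is the largest value of $|b(\gamma(I))|$ over the arcs $I$ inside $Q$, of diameter at least $s$, that are crosscuts of squares of the grid $g\mathbb Z^2$.

**Lemma 4.2.** *Let $\delta>0$. For every sufficiently small $g$, there exist $s>0$ and $N_1,N_2<\infty$, depending only on $\theta,\delta,g$, and an event of probability at least $1-\delta$, on which the following hold for every weight $b$ supported on triangles of diameter at most $s$.*

(a) *Every arc inside $Q$ may be cut into at most $N_1$ pieces. Some of them are crosscuts of grid squares and have diameter at least $s$. The sum of $m_b$ over the others is at most $\delta H^*$.*

(b) *Every defect of an arc inside $Q$ has modulus at most $\delta H^*/N_1+N_2W_{\rm rim}$.*

*In particular, on this event,*
$$\max_{I\text{ inside }Q}|b(\gamma(I))|\le2\delta H^*+N_1W_{\rm cut}+N_1N_2W_{\rm rim}.\tag{4.1}$$

*Proof.* We choose scales $g\gg r\gg\eta\gg s$, in that order, and require the following events, with suitable constants $c$ and $C$.

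(i) For $\rho\in\{r,\eta,s\}$ and all $y\in Q$, at most $\rho^{-\varepsilon}$ disjoint arcs of diameter at least $c\rho$ meet $B(y,C\rho)$.

(ii) Among the points $y\in r\mathbb Z^2$ within distance $Cr$ of the grid lines in $Q$, at most $r^{-1+\kappa-\varepsilon}$ are such that $h(y)\le Cr$ and some arc of diameter at least $g$ meets $B(y,Cr)$.

(iii) The number of $(Cs,c\eta)$-double points within distance $Cs$ of $Q$ is at most $s^{-1+\kappa/2-\varepsilon}$.

By Lemma 3.2, (3.1) and Lemma 4.1, the probability of each event tends to $1$ as its scale tends to $0$ with the earlier scales fixed. Below, a set of triangles is called *active* if it meets the support of $b$. Inactive pieces contribute nothing.

(a) An arc $I$ of diameter less than $g$ is left whole. Otherwise, take as pieces its initial and final portions inside a grid square, and all crosscuts of grid squares that it contains with diameter at least $r$. Cut each remaining gap successively into minimal pieces of diameter at least $r$, leaving a smaller piece at the end if necessary. By (i), there are at most $N_1=r^{-3}$ pieces.

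Consider an active piece of a gap. By (G1) and (G2), it has diameter at most $Cr$, and $h\le Cr$ nearby. It lies within $Cr$ of the grid lines, since all crosscuts in a gap have diameter less than $r$. It is therefore close to one of the points counted in (ii). Each piece of a gap, except possibly the last along $I$, either has diameter at least $r$ or is followed by a piece that does. By (i), at most $Cr^{-\varepsilon}$ of them are close to any one point.

By (G3), the sum of $m_b$ over the pieces other than the chosen crosscuts is at most
$$2H(Cg)+Cr^{-1+\kappa-2\varepsilon}H(Cr)\le C\big(g^{1-\varepsilon}+r^{\kappa-3\varepsilon}\big)H^*.$$
This is at most $\delta H^*$ when $g$ and $r$ are small.

(b) Since rims do not cross, those contributing to a defect may be listed as $P_1,\dots,P_m$ in such a way that the sub-arcs $J_1\supset\dots\supset J_m$ that they span are nested. Let $J_{m+1}$ be the cutting point. The black walk is at the same vertex $c_i$ at both ends of $J_i$.

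For $i<j$, let $J_{ij}^-$ and $J_{ij}^+$ be the two components of $J_i\setminus J_j$. Their frontiers run from $c_i$ to $c_j$ and back, and
$$P_i\cup\dots\cup P_{j-1}=\gamma(J_{ij}^-)\cup\gamma(J_{ij}^+).\tag{4.2}$$
We call such a union a *group* with *base* $c_i$. A group of diameter at most $\rho$ contributes at most $2H(\rho)$ to the defect.

A list of consecutive rims is *grouped at scale* $\rho$ as follows. Each rim of diameter at least $\rho$ forms a group by itself, called *large*. Each run of the other rims is cut successively into groups with diameter in $[\rho,2\rho)$, leaving a smaller group at the end if necessary. By (4.2) and (G3), each group of diameter at least $\rho$ supplies an arc of diameter at least $c\rho$ that meets an edge at its base. The arcs supplied by different groups are disjoint.

Let $i_0$ be the first index with $|c_{i_0}-c_1|\ge\eta$, and $i_1$ the last with $|c_{i_1}-c_{m+1}|\ge\eta$. If there is no such index, take $i_0=m+1$ or $i_1=0$, respectively. Group the rims with $i<i_0$ at scale $\eta$, and do the same for the remaining rims with $i>i_1$. In each of these two lists, the bases lie in a disc of radius $\eta$. By (i) and (G1), at most $C\eta^{-\varepsilon}$ of the groups are active and not large.

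Group the rims with $i_0\le i\le i_1$ at scale $s$. For such $i$, the four arcs $J^\pm_{1i}$ and $J^\pm_{i,m+1}$ are disjoint and have diameter at least $c\eta$. Hence every active group that is not large lies within $Cs$ of a double point counted in (iii). By (i), there are at most $Cs^{-\varepsilon}$ such groups near each double point.

Finally, by (i), there are at most $s^{-3}$ large groups in total. The defect is therefore at most
$$C\eta^{-\varepsilon}H(2\eta)+Cs^{-1+\kappa/2-2\varepsilon}H(2s)+s^{-3}W_{\rm rim}\le C\big(\eta^{1-2\varepsilon}+s^{\kappa/2-3\varepsilon}\big)H^*+s^{-3}W_{\rm rim}.$$
It remains to choose $\eta$ and then $s$ sufficiently small. ∎

### 4.3. Proof of Proposition 3.5

We may assume that $p\varepsilon\ge3$. Fix a disc $B_0$. Let $K$ be the least constant for which the stated inequality holds for all discs of radius at most that of $B_0$, and all tame weights supported on triangles contained in both discs. Only finitely many triangles are involved, so $K<\infty$. We show that, if $K$ exceeds a constant depending on $p$ and $\theta$, then the inequality holds with $K/2$. This contradiction proves the proposition.

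Take such a disc and weight, and rescale so that $r=1$. Write $Y=Y(b;x,1)$. There is nothing to prove for $\lambda\le K/2$.

**Large $\lambda$.** Let $\eta$ be small. Write $b=b_0+\sum_{i=1}^\nu b_i$ with $\nu\le C\eta^{-2}$. Here $b_0$ is the restriction of $b$ to the triangles of diameter exceeding $\eta/2$. The other $b_i$ are restrictions to sets of triangles contained in discs $B(x_i,\eta)$, with distinct centres $x_i\in(\eta/4)\mathbb Z^2$. Put $Y_i=Y(b_i;x_i,\eta)$. By (R2),
$$Y\le C_\eta+3\sum_iY_i.$$

Each $Y_i$ is independent of all but $C$ of the others. Suppose that $Y>\lambda\ge2C_\eta$. Then either some $Y_i$ exceeds $c\lambda$, or two independent ones both exceed $\lambda/(12\nu)$. Therefore
$$\mathbb P(Y>\lambda)\le C\eta^{-2}\Big(\frac{K\eta}{c\lambda}\Big)^p+\nu^2\Big(\frac{12\nu K\eta}{\lambda}\Big)^{2p}.$$

Since $p>2$, we may fix $\eta$ so that the first term is at most $\frac12(K/2\lambda)^p$. There then exists $L=L(p,\theta)\ge1$ such that the second term obeys the same bound for $\lambda\ge LK$. This settles the range $\lambda\ge LK$, provided that $K\ge2C_\eta$.

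**Intermediate $\lambda$.** It now suffices to show that
$$\mathbb P(Y>K/2)\le(2L)^{-p}.\tag{4.3}$$
Apply Lemma 4.2 with some $\delta$. The triangles of diameter exceeding $s$ contribute at most a constant $C_\delta$ to $Y$, so we remove them from the support of $b$.

Let $N-1$ be the number of crosscuts of $Q$ that pass through a triangle contained in $B(x,1)$. Such crosscuts have diameter at least $c$, so that $N$ has an exponential tail by Lemma 3.2. By (4.1), with probability at least $1-\delta$,
$$Y\le C_\delta+N\big(2\delta H^*+C_\delta(W_{\rm cut}+W_{\rm rim})\big).$$
By Lemma 2.2, $W_{\rm cut}$ and $W_{\rm rim}$ have second moments at most $C_\delta$.

For $s\le\rho\le\frac14$, the active triangles of a frontier of diameter at most $\rho$ lie in one of $C\rho^{-2}$ discs of radius $4\rho$. By the definition of $K$,
$$\mathbb P\big(H(\rho)>\lambda\rho\big)\le C\rho^{-2}(8K/\lambda)^p.\tag{4.4}$$
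Summing over dyadic $\rho$, we obtain $\mathbb P(H^*>\lambda K)\le C_p\lambda^{-p}$, where $C_p$ does not depend on $\delta$.

We may therefore choose $\delta=\delta(p,\theta)$ so that $Y\le K/4+C(p,\theta)$ with probability at least $1-(2L)^{-p}$. This gives (4.3) when $K$ is large. ∎

### 4.4. Proof of Proposition 3.6

All limits in $n$ are taken along $\mathcal U$, and we write $b$ for $b_n$. Inequality (4.4) now holds with $K=K(p,\theta)$, for every $p$, every fixed $\rho$ and all large $n$. In particular, $H^*$ is tight, uniformly in the parameter $\delta$ of Lemma 4.2. By rescaling, both statements, and the lemma itself, apply in squares of any fixed size.

By (3.8) and (3.1), $W_{\rm rim}\to0$ in probability. By Lemma 4.2(b),
$$\text{the largest defect of an arc in any fixed square tends to }0\text{ in probability.}\tag{4.5}$$

The next lemma joins independent crosscuts into one interface. The proof needs no separation of arms in the sense of Kesten [14]. Indices are read modulo $k$.

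**Lemma 4.3.** *Let $k\ge1$ and $m,d,R>0$. The following holds for all $\rho$ smaller than a constant depending only on these numbers and $\theta$. Let $D_1,\dots,D_k\subset B(0,R)$ be open convex sets with disjoint closures. Let $x_1,\dots,x_k\in B(0,R)$ be at mutual distances at least $d$, and suppose that each set $B(x_j,2\rho)\setminus\bigcup_iD_i$ is star-shaped about $x_j$.*

*For each $n$, let $\mathcal I_j$ be a set of possible crosscuts of $D_j$, of diameter at least $d$, running from $B(x_{j-1},\rho)$ to $B(x_j,\rho)$. Suppose that the mean number of members of $\mathcal I_j$ present in the colouring has limit at least $\rho^m$. Then, for $\mathcal U$-almost all $n$, there exist $I_j\in\mathcal I_j$ with*
$$\Big|\sum_jb(\gamma(I_j))\Big|\le\rho^{1/2}.$$

*Proof.* Fix $I_j\in\mathcal I_j$ for each $j$, and condition on their presence. This prescribes the colours of the vertices adjacent to them. The prescriptions are compatible because the $D_j$ are disjoint. We realize the conditional law by overwriting an independent fair colouring $\sigma$.

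The triangle beyond each end of $I_j$ has a vertex outside $D_j$, and is not traversed by $I_j$. For large $n$, we may therefore join the end of $I_j$ to the start of $I_{j+1}$ by a curve $\zeta_j\subset B(x_j,2\rho)$, in such a way that the $I_j$ and $\zeta_j$ form a Jordan curve $\mathcal J$. Away from the $\zeta_j$, prescribed black vertices lie to the left of $\mathcal J$, and prescribed white vertices to its right.

By Lemma 3.1, with probability at least $c^k$, the colouring $\sigma$ contains both a black and a white circuit around each disc $B(x_j,3\rho)$, within $B(x_j,C\rho)$. After overwriting, an edge of such a black circuit can be bichromatic only if it has a prescribed white endpoint. Its midpoint then lies on $\mathcal J$ or to its right. Thus no interface crosses the black circuit strictly to the left of $\mathcal J$. Likewise, none crosses the white circuit strictly to the right of $\mathcal J$.

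Follow the interface onwards from the end of $I_j$, until it reaches the start of one of the $I_i$. Within $B(x_j,C\rho)$ it can change sides of $\mathcal J$ only at $\zeta_j$, which lies inside both circuits. So it cannot leave $B(x_j,C\rho)$, and it must arrive at the start of $I_{j+1}$.

Call the tuple *glued* if its members lie in order on one closed interface, joined by arcs contained in the discs $B(x_j,C\rho)$. Let $X$ be the number of tuples present, and $X'\le X$ the number that are present and glued. We have shown that $\mathbb EX'\ge c^k\,\mathbb EX$. By independence, $\lim\mathbb EX\ge\rho^{mk}$, and by Lemma 3.2, $\mathbb EX^2$ is bounded. The Cauchy–Schwarz inequality gives
$$\lim\mathbb P(X'>0)\ge c'\rho^{2mk},$$
where $c'>0$ does not depend on $\rho$.

An arc that goes once around an interface has empty frontier. For a glued tuple, $|\sum_jb(\gamma(I_j))|$ is therefore at most $kH(C\rho)$ plus the moduli of $2k-1$ defects. By (4.4),
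$$\lim\mathbb P\big(H(C\rho)>\rho^{2/3}\big)\le C_{p,R}\,\rho^{p/3-2},$$
and this is less than $c'\rho^{2mk}/2$ when $p$ is large and $\rho$ is small. By (4.5), with positive probability there is a glued tuple satisfying the stated inequality. ∎

*Proof of Proposition 3.6.*

**Step 1. Construction of $\varphi$.** Let $x\ne y$ and $a\in(0,\pi/6]$. Take the open rhombus with diagonal $[x,y]$ and angle $a$ at $x$ and $y$. Cut off these two corners, perpendicularly to the diagonal, at distance $\rho/2$ from $x$ and $y$. Call the resulting hexagon $D(x,y,a,\rho)$.

Suppose first that $|x-y|=1$. Choose a polygonal line along the middle of each half of the hexagon, prolonged a little beyond both short sides. Each line may be covered by $C_a\log(1/\rho)$ discs, whose radii are a small multiple of their distance from $\{x,y\}$. By Lemma 3.1 and the Harris inequality, there is probability at least $\rho^{C_a}$, for large $n$, that all discs on the left are surrounded by nearby black circuits and all those on the right by nearby white circuits. These circuits contain a black and a white path along the hexagon. Between the two paths runs a crosscut from $B(x,\rho)$ to $B(y,\rho)$.

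By Proposition 3.5, the probability that some crosscut has $|b(\gamma)|>1/\rho$ decays faster than any power of $\rho$. By the pigeonhole principle, there exists $m=m(a)$ with the following property. For each small $\rho$, there is a number $v=v(x,y,a,\rho)$, with $|v|\le1/\rho$, such that a crosscut as above satisfying $|b(\gamma)-v|\le\rho$ is present with limiting probability at least $\rho^m$. For general $x$ and $y$ we define $v$ by rescaling. The hypotheses of the proposition are unchanged by rescaling.

Let $\rho/2\le\rho'\le\rho$, and let $a,a'$ be two angles. Complete $[x,y]$ to an equilateral triangle, and use the hexagons with parameters $(\pi/6,\rho)$ on its other two sides. Apply Lemma 4.3 twice, with parameters $(a,\rho)$ and then $(a',\rho')$ on $[x,y]$, and subtract. When $|x-y|=1$ and $\rho$ is small in terms of $a,a',\theta$, this gives
$$|v(x,y,a,\rho)-v(x,y,a',\rho')|\le3\rho^{1/2}.$$
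Hence $\Phi(x,y)=\lim_{\rho\to0}v(x,y,a,\rho)$ exists and does not depend on $a$. Summing the last bound with $a=a'=\pi/6$, starting from a value of $\rho$ that depends only on $\theta$, and rescaling, we find that $|\Phi(x,y)|\le C|x-y|$.

By Lemma 4.3 with $a$ small, the sum of $\Phi$ around any simple polygon vanishes. Comparing a convex quadrilateral with its two triangles shows that $\Phi$ is antisymmetric. The identity for triangles then shows that $\Phi(x,y)=\varphi(y)-\varphi(x)$ for some function $\varphi$, which is Lipschitz.

**Step 2. Crosscuts.** Fix an open square $S$ and $d>0$. Associate with each crosscut $I$ of $S$, of diameter at least $d$, the triple consisting of its starting point, its endpoint and $b(\gamma(I))$. The intensity measures of these triples are bounded and tight on $\mathbb C^3$, by Lemma 3.2 and Proposition 3.5. Let $\nu$ be their limit.

By the Borel–Cantelli lemma, $\nu$-almost every triple $(x,y,v)$ has the property that its $\rho$-neighbourhood has measure at least $\rho^7$ for all small dyadic $\rho$. Fix such a triple, and note that $x,y\in\partial S$.

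If $x=y$, Lemma 4.3 with $k=1$ gives $v=0$. If $x\ne y$, join $y$ to $x$ by a simple polygonal path that lies outside $\overline S$ except for its endpoints, where it is transversal to $\partial S$. Apply Lemma 4.3 to $S$ and to thin hexagons along this path, and let $\rho\to0$. In both cases $v=\varphi(y)-\varphi(x)$.

It follows that the largest value of $|(b-d\varphi)(\gamma(I))|$, over the crosscuts of $S$ with diameter at least $d$, tends to $0$ in probability.

**Step 3. General arcs.** The weight $b'=b-d\varphi$ is tame up to a constant factor, and has the same sums around rims as $b$. For this weight, both $W_{\rm rim}$ and $W_{\rm cut}$ tend to $0$ in probability. Since $\delta$ is arbitrary in (4.1),
$$\max_{I\text{ inside }Q}|b'(\gamma(I))|\to0\quad\text{in probability.}\tag{4.6}$$

Finally, let $S$ be a dyadic square. Apply Lemma 4.2(a) to the weight $b'1_S$, using a grid that contains the sides of $S$. By (R2), $|(b'1_S)(\gamma(I))|$ is at most the sum of $m_{b'1_S}$ over the pieces of $I$. On a crosscut of a grid square, $b'1_S$ equals either $b'$ or $0$, so these pieces contribute at most $N_1$ times the maximum in (4.6). The other pieces contribute at most $\delta H^*$. Let $n\to\infty$ along $\mathcal U$, and then $\delta\to0$. ∎

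## References

[1] Astala, K., Iwaniec, T. and Martin, G. (2009). *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*. Princeton Univ. Press.

[2] Beffara, V. (2008). Is critical 2D percolation universal? In *In and Out of Equilibrium 2*. Progress in Probability **60** 31–58. Birkhäuser.

[3] Beffara, V. (2013). Critical percolation on mesoscopic triangulations. Preprint.

[4] Benjamini, I. (2015). Percolation and coarse conformal uniformization. arXiv:1510.05196.

[5] van den Berg, J. and Nolin, P. (2021). On the four-arm exponent for 2D percolation at criticality. In *In and Out of Equilibrium 3*. Progress in Probability **77**. Birkhäuser.

[6] Bollobás, B. and Riordan, O. (2006). *Percolation*. Cambridge Univ. Press.

[7] Cardy, J. L. (1992). Critical percolation in finite geometries. *J. Phys. A* **25** L201–L206.

[8] Duminil-Copin, H., Kozlowski, K. K., Krachun, D., Manolescu, I. and Oulamara, M. (2020). Rotational invariance in critical planar lattice models. arXiv:2012.11672.

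[9] Feng, Y. (2026). A heuristic derivation of Cardy's formula for the high-temperature Ising model. arXiv:2611.35535.

[10] Grimmett, G. (1999). *Percolation*, 2nd ed. Springer.

[11] Grimmett, G. R. and Manolescu, I. (2013). Universality for bond percolation in two dimensions. *Ann. Probab.* **41** 3261–3283.

[12] Grimmett, G. R. and Manolescu, I. (2014). Bond percolation on isoradial graphs: criticality and universality. *Probab. Theory Related Fields* **159** 273–327.

[13] Hansen, U. T. and Manolescu, I. (2026). Universality of large-scale geometry for critical random-cluster models. arXiv:2611.00425.

[14] Kesten, H. (1987). Scaling relations for 2D-percolation. *Comm. Math. Phys.* **109** 109–156.

[15] Khristoforov, M. and Smirnov, S. (2021). Percolation and O(1) loop model. arXiv:2111.15612.

[16] Langlands, R., Pouliot, P. and Saint-Aubin, Y. (1994). Conformal invariance in two-dimensional percolation. *Bull. Amer. Math. Soc.* **30** 1–61.

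[17] Murat, F. and Tartar, L. (1997). H-convergence. In *Topics in the Mathematical Modelling of Composite Materials* 21–43. Birkhäuser.

[18] OpenAI (2026). Cardy's formula for critical Poisson–Voronoi percolation. Preprint, github.com/openai/math.

[19] OpenAI (2026). Square-lattice FK interfaces and nested loops for $1\le q<4$. Preprint, github.com/openai/math.

[20] Rodin, B. and Sullivan, D. (1987). The convergence of circle packings to the Riemann mapping. *J. Differential Geom.* **26** 349–360.

[21] Schramm, O. and Smirnov, S. (2011). On the scaling limits of planar percolation (with an appendix by C. Garban). *Ann. Probab.* **39** 1768–1814.

[22] Smirnov, S. (2001). Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits. *C. R. Acad. Sci. Paris Sér. I Math.* **333** 239–244.
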